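\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cn}{\operatorname{cn}}
\newcommand{\ct}{\operatorname{ct}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title{The isoperimetric problem in Grushin spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem in the Grushin space $\R^h\times\R^k$
for all dimensions and all exponents, with no symmetry or regularity
assumption on the competitors. The minimizer is unique up to dilations and
vertical translations. It is convex, and it is bounded by a doubly rotational
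sphere of constant mean curvature (CMC). The proof is by calibration. It also
gives the uniqueness of isoperimetric sets and of compact embedded CMC
hypersurfaces in the product of two hyperbolic spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the isoperimetric sets of Grushin spaces. Given integers
$h,k\geq1$ and a real number $\alpha>0$, the Grushin space is $\R^h\times\R^k$
with the Lebesgue measure and the perimeter associated with the vector fields
$\partial_{x_i}$ and $|x|^\alpha\partial_{y_j}$. An isoperimetric inequality with
a non-optimal constant goes back to \cite{FGW}. Monti and Morbidelli \cite{MM}
found the minimizers when $h=k=1$. Franceschi and Monti \cite{FM} proved that
minimizers exist and have the form $\{|y|<f(|x|)\}$, but for $h\geq2$ only among
sets that are already spherically symmetric in $x$. They identified $f$ when
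$k=1$. This left two questions: symmetry for $h\geq2$, and uniqueness for
$k\geq2$. We answer both.

It costs little to work in a wider setting. Let $M$ and $N$ have dimensions $h$
and $k$, each being a Euclidean space or a hyperbolic space of dimension at
least two and any constant negative curvature. We fix origins and let $r$ and
$s$ be the distances of $x\in M$ and $y\in N$ from them. Let $\lambda=\lambda(r)$
be continuous for $r\geq0$, and smooth and positive for $r>0$. A measurable set
$E\subset M\times N$ has Riemannian volume $|E|$ and perimeter
\begin{equation}\label{per}
 P(E)=\sup\Big\{\int_E(\div_x\varphi+\lambda\div_y\psi)\,dx\,dy:
 (\varphi,\psi)\in C^1_c,\ |\varphi|^2+|\psi|^2\leq1\Big\},
\end{equation}
where $\varphi$ is tangent to $M$ and $\psi$ to $N$. We always assume one of the
following conditions.
\begin{itemize}
\item[(G)] $\lambda_r>0$ for $r>0$, and $\log\lambda$ is a convex function of
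$\log X$, where $X=X(r)$ is the volume of a ball of radius $r$ in $M$.
\item[(P)] $\lambda\equiv1$ and $M$ is hyperbolic.
\end{itemize}
Grushin spaces fall under (G), with Euclidean factors and $\lambda=r^\alpha$.
Under (P), $P$ is the Riemannian perimeter of the product.

Our proof shares the use of the normal of a CMC sphere with
the sub-calibration argument of Franceschi, Montefalcone
and Monti \cite[Section 6]{FMM} for CMC spheres in the Heisenberg group, which
builds on \cite{R,FLM}. There, the unit normal of the sphere is extended by means
of a foliation, and the perimeter of a competitor is tested against the
extension. The foliation only fills a vertical half-cylinder, so the perturbation
has to stay inside it. Our calibration has no such restriction and depends on
the competitor. It is built on the vertical cylinders over the level sets of
$x\mapsto|E_x|$, where $E_x\subset N$ is the section of $E$. Each cylinder carries the
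normal angle of one parallel of the sphere, selected by matching volumes. The
matching is borrowed from the Knothe--Gromov proof of the Euclidean inequality
\cite{K,MS}.

In Section \ref{S2}, we construct a CMC sphere enclosing any given volume $V$.
Its profile is in general not explicit. We obtain it by shooting, in such a way
that a certain function $G$, see \eqref{G}, is positive along it.

In Section \ref{S3}, we build the calibration. It bounds $P(E)$ from below by a
one-dimensional integral whose integrand is convex in logarithmic variables.
The sign of $G$ then shows that the sphere minimizes this integral.

In Section \ref{S4}, we analyze the equality case. By Theorem \ref{main}, the
region $E_V$ bounded by the sphere is the only isoperimetric set of volume $V$, up
to the natural symmetries. For Grushin spaces this is Theorem \ref{grushin}.
When $k=1$, it gives the sharp inequality
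\begin{equation}\label{sharp}
 P(E)\geq\frac{hQ}{Q-1}\Big(2\omega_h\int_0^{\pi/2}\sin^Q\theta\,d\theta\Big)^{1/Q}
 |E|^{\frac{Q-1}{Q}},\qquad Q=h+1+\alpha,
\end{equation}
for all sets of finite measure, where $\omega_h$ is the volume of the unit ball of
$\R^h$.

Solutions of the isoperimetric problem in the Heisenberg groups were recently
given by Chen, Kao and Lien \cite{CKL1,CKL2} in the sub-Riemannian case, and by
Espinar and Mira \cite{EM} in the three-dimensional Riemannian case. For
$\alpha=k=1$ and $h$ even, $P(E)$ is at least the average of the Heisenberg
perimeters of $E$ and of its reflection in $y$, so this case of \eqref{sharp}
also follows from \cite{CKL1,CKL2}. We do not use these works.

Section \ref{S5} concerns case (P). The uniqueness of isoperimetric sets and of
compact embedded CMC hypersurfaces in these products was studied by W.-T.~Hsiang
and W.-Y.~Hsiang \cite{HH}, who proved that both are $O(h)\times O(k)$-invariant.
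In Theorem \ref{alex}, we show that every connected such hypersurface bounds a
copy of some $E_V$ and is determined by its mean curvature. Some cases of our
results under (P), including the product of the hyperbolic plane with a line,
are contained in \cite{HH}. We are not aware of a proof of the general statement.

\section{Concentric stationary spheres of every volume}\label{S2}

This section is devoted to the ordinary differential equation for doubly
rotational CMC hypersurfaces. We begin with some facts on the two factors.

For a factor of dimension $d$ and curvature $-c^2$, let $\sn(r)=\sinh(cr)/c$, or
$\sn(r)=r$ if $c=0$, and set $\cn=\sn'$ and $\ct=\cn/\sn$. Let $X(r)$ be the volume
of a ball of radius $r$ and $I(X)$ its perimeter, with $I(0)=0$. Then $X_r=I$ and
$I'(X)=(d-1)\ct$. Balls are the only isoperimetric sets of the factor. For a
radial function $u$, we write $\bar u(r)$ for its mean over the ball of radius
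$r$. Define
\[
 j=d-1+\cn^{-2},\qquad n=\bar j .
\]
Since $j$ is nonincreasing, so is $n$, and
\begin{equation}\label{jn}
 d-1<j\leq n\leq d .
\end{equation}
Moreover, $j<n$ for $r>0$ if the factor is hyperbolic.

\begin{lemma}\label{factor}
We have $I=nX\ct$ and $XI'<I$. The functions $\log I$ and $I'$ are convex in
$\log X$.
\end{lemma}

\begin{proof}
Integrating $(I/\ct)_r=jI$ gives the first formula. Hence $XI'/I=(d-1)/n$ is
nondecreasing and less than $1$. Next,
$X\,d(\ct)/dX=-1/(n\sn\cn)$. By \eqref{jn} we have
$n_r=n(j-n)\ct\geq-n\ct$. Thus $n\sn$ is nondecreasing, and so is $n\sn\cn$.
\end{proof}

From now on, the index $1$ refers to $M$ and to functions of $r$, and the index
$2$ to $N$ and to functions of $s$. The volumes of balls are $X=X(r)$ in $M$ and
$Y=Y(s)$ in $N$. When convenient, we regard $\lambda$ as a function of $X$.

A curve in the quadrant $r,s>0$ generates a hypersurface that is stationary for
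$P(E)-H|E|$ when, in a suitable parameter $t$,
\begin{equation}\label{ode}
 \dot r=b,\qquad \dot s=-\lambda a,\qquad
 \dot\theta=H-(h-1)a\ct_1-(k-1)\lambda\kappa ,
\end{equation}
where
\[
 a=\sin\theta,\qquad b=\cos\theta,\qquad \kappa=b\ct_2 .
\]
We call the constant $H$ the mean curvature. Along a solution, define
\begin{equation}\label{G}
\begin{split}
 q&=\dot\theta-\lambda\kappa\cn_2^{-2},\\
 G&=Y(H-aI_1')-\lambda bI_2=Y\big(\dot\theta-(n_2-k+1)\lambda\kappa\big).
\end{split}
\end{equation}
By \eqref{jn} we have $G\leq Yq$. As long as $|\theta|<\pi/2$ we can use $r$ as the
parameter. Then $\dot\theta=a_r$, $s_r=-\lambda a/b$, and
\begin{equation}\label{der}
 \kappa_r=-\frac ab\,q\ct_2,\qquad
 G_r=-Y\big[(h-1)(a\ct_1)_r+n_2\kappa\lambda_r\big].
\end{equation}
For the second formula, note that $\lambda b_rI_2=a_rY_r$. The terms containing
$Y_r$ therefore add up to $Y_r(H-aI_1'-a_r-\lambda bI_2')$, which vanishes by
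\eqref{ode}.

We consider the solutions that start from $r=0$, $s=s_0>0$, $\theta=0$. With
$w=H-(k-1)\lambda\kappa$, the last equation in \eqref{ode} reads $(I_1a)_r=I_1w$.
So the initial value problem is equivalent to
\begin{equation}\label{int}
 a=\frac{\bar w}{n_1\ct_1},\qquad s=s_0-\int_0^r\frac{\lambda a}{b}\,dr .
\end{equation}
Since $1/\ct_1\leq r$, the contraction principle gives a unique solution near
$r=0$, depending continuously on $(s_0,H)$. We continue it by \eqref{ode} as long
as $r,s>0$. The formula
\begin{equation}\label{ar}
 a_r=w-(h-1)\bar w/n_1
\end{equation}
shows that $G$ is continuous in $(t,s_0,H)$, up to $t=0$.

\begin{lemma}\label{sign}
Assume that $|\theta|<\pi/2$, $s>0$ and $q\geq0$ for $0<r\leq\rho$. Then, on this
interval, $a_r>0$, $\kappa$ is nonincreasing, and $G_r<0$.
\end{lemma}

\begin{proof}
From $q\geq0$ we get $a_r>0$. Hence $a>0$ and $\bar w>0$, and $\kappa_r\leq0$ by
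\eqref{der}. Fix $r$ and let $e=X\lambda_X/\lambda\geq0$. By the convexity of
$\log\lambda$, we have $\lambda(X')\geq\lambda(X)(X'/X)^e$ for $0<X'<X$. Thus
$\bar\lambda\geq\lambda/(1+e)$, and
$\lambda-\bar\lambda\leq e\lambda=\lambda_r/(n_1\ct_1)$. Since
$\overline{\lambda\kappa}\geq\kappa\bar\lambda$, we obtain
\[
 w-\bar w\geq-\frac{(k-1)\kappa\lambda_r}{n_1\ct_1}.
\]
By \eqref{int} and \eqref{ar}, $(a\ct_1)_r=(w-j_1\bar w/n_1)\ct_1$. Inserting this
into \eqref{der} yields
\[
 -\frac{G_r}{Y}\geq(h-1)\Big(1-\frac{j_1}{n_1}\Big)\bar w\ct_1
 +\Big(n_2-(k-1)\frac{h-1}{n_1}\Big)\kappa\lambda_r .
\]
Both terms are nonnegative by \eqref{jn}. The first is positive in case (P), and
the second in case (G).
\end{proof}

\begin{definition}
A solution is \emph{closed} if there is $R\in(0,\infty)$ such that $|\theta|<\pi/2$,
$s>0$ and $G>0$ for $0\leq r<R$, and $s\to0$ as $r\to R$. We then write $s=f(r)$ and
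\[
 E_f=\{(x,y)\in M\times N:\ r<R,\ s<f(r)\}.
\]
\end{definition}

Lemma \ref{sign} applies to a closed solution. In particular $\kappa$ is bounded,
so $b\to0$ and $G\to0$ as $r\to R$. The angle $\theta$ increases from $0$ to
$\pi/2$, with $0<a_r\leq H$. The function $f$ is decreasing and concave, because
$f_r=-\lambda\tan\theta$. The boundary of $E_f$ is a sphere of class $C^1$.

\begin{theorem}\label{exist}
For every $V>0$ there is a closed solution with $|E_f|=V$.
\end{theorem}

\begin{proof}
In place of $H$ we use the value $\beta$ of $G/Y$ at $r=0$. By \eqref{G} and
\eqref{ar},
\begin{equation}\label{beta}
 H=h\beta+\lambda(0)\ct_2(s_0)\big[k-1+h(n_2(s_0)-k+1)\big].
\end{equation}
The parameters range over $(s_0,\beta)\in(0,\infty)\times[0,\infty)$.

\emph{Step 1: three types of solutions.}
Let $\mathcal U_+$ be the set of parameters such that, for some $t_1$, we have
$G>0$ on $[0,t_1]$ and $\theta(t_1)>\pi/2$. Let $\mathcal U_-$ be the set of those
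such that, for some $t_1$, we have $|\theta|<\pi/2$ on $[0,t_1]$ and $G(t_1)<0$.
These sets are relatively open and disjoint. They do not meet the set
$\mathcal C$ of parameters of closed solutions. We claim that the three sets
cover all parameters, so that $\mathcal C$ is relatively closed.

If $\beta=0$, Lemma \ref{sign} shows that $G$ cannot be nonnegative on any interval
$(0,\rho]$. So the parameter lies in $\mathcal U_-$.

If $\beta>0$, let $[0,R)$ be the largest interval of values of $r$ on which
$|\theta|<\pi/2$, $s>0$ and $G>0$. There $\theta$ increases and $s$ is decreasing
and concave, so $R<\infty$. If $s\to0$ at $R$, the solution is closed. Otherwise,
it reaches $r=R$ at a finite time $t_1$ and continues beyond it. If
$\theta(t_1)<\pi/2$, then $G=0$ and $G_r<0$ at $R$, and the parameter lies in
$\mathcal U_-$. If $\theta(t_1)=\pi/2$, then $Y\dot\theta=G\geq0$ at $t_1$.
Equality would force the solution to coincide with the one having $r\equiv R$ and
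$\theta\equiv\pi/2$, which is impossible. So the parameter lies in $\mathcal U_+$.

\emph{Step 2: for each $\delta>0$ there is $H_\delta>0$ such that all parameters
with $s_0\geq\delta$ and $H\geq H_\delta$ lie in $\mathcal U_+$.}
By \eqref{beta}, $\beta>0$ when $H$ is large. For $r<\min\{R,1\}$ we have
$\lambda\kappa\leq\lambda(1)\ct_2(\delta)$. Let $2c=1-(h-1)/n_1(1)>0$. For large $H$,
\eqref{ar} and \eqref{G} give $a_r\geq cH$ and $G/Y\geq cH/2$ on this interval.
Hence $R\leq1/(cH)<1$ and
\[
 s_0-s(R)\leq\frac{\lambda(1)}{cH}\int_0^1\frac{a\,da}{\sqrt{1-a^2}}<\delta .
\]
Thus $s$ and $G$ are positive at $R$, and we conclude by Step 1.

\emph{Step 3: on $\mathcal C$, the volume tends to $\infty$ as $s_0\to\infty$ and to
$0$ as $s_0\to0$.}
If $s_0\geq1$, then $a_r\leq H<H_1$. So $a\leq1/2$ up to $r_1=1/(2H_1)$, and for
large $s_0$ we get $|E_f|\geq X(r_1)\,Y(s_0-r_1\lambda(r_1))$.

Now let $s_0$ be small and suppose that $R\geq2$. By concavity,
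$\lambda(1)\tan\theta(1)\leq s_0$, so $b\geq1/2$ on $[0,1]$. Then $q\geq0$ gives
$a_r\geq\lambda/(4s_0)$ on $[0,1]$, which contradicts $a\leq1$. Hence $R<2$ and
$|E_f|\leq X(2)Y(s_0)$.

\emph{Step 4: the set $E_f$ depends continuously in $L^1$ on the parameter in
$\mathcal C$.}
Let the parameters of $f_i$ converge to those of $f$, and extend all profiles by
zero. Then $f_i\to f$ in $C^1([0,\rho])$ for every $\rho<R$. Since $f_i$ is concave
on its support, the supports are uniformly bounded. Since $f_i$ is nonincreasing
and $f(\rho)\to0$ as $\rho\to R$, we get $f_i\to f$ uniformly.

\emph{Step 5: conclusion.}
By Step 3, choose $\delta<\delta'$ such that closed solutions have volume less than
$V$ when $s_0=\delta$, and greater than $V$ when $s_0=\delta'$. On the rectangle
$\mathcal R=[\delta,\delta']\times[0,H_\delta]$, the function
\[
 F_1=\operatorname{dist}(\cdot,\mathcal R\setminus\mathcal U_+)
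 -\operatorname{dist}(\cdot,\mathcal R\setminus\mathcal U_-)
\]
vanishes only on $\mathcal C$. It is negative for $\beta=0$ and positive for
$\beta=H_\delta$.

Suppose that no closed solution has volume $V$. Let $K_-$ be the union of the side
$s_0=\delta$ with the points of $\mathcal C\cap\mathcal R$ of volume less than $V$.
Let $K_+$ be the union of the side $s_0=\delta'$ with those of volume greater than
$V$. These sets are disjoint and, by Step 4, compact. The function
$F_2=\operatorname{dist}(\cdot,K_-)-\operatorname{dist}(\cdot,K_+)$ is negative on
$K_-$ and positive on $K_+$. By the Poincar\'e--Miranda theorem, $F_1$ and $F_2$
have a common zero. This is impossible, because
$\mathcal C\cap\mathcal R\subset K_-\cup K_+$.
\end{proof}

\begin{remark}\label{explicit}
If $M=\R^h$ and $k=1$, then \eqref{int} gives $a=r/R$ with $R=h/H$, and
\[
 f(r)=\int_r^R\frac{\rho\,\lambda(\rho)}{\sqrt{R^2-\rho^2}}\,d\rho .
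\]
For $h=2$, the weight $\lambda=(\varepsilon^6+\sigma^2r^2)^{1/2}$ satisfies (G) and
produces the profile of the CMC spheres in \cite{FMM}. For $\varepsilon=0$, this is
the profile of Pansu's sphere.
\end{remark}

\section{Calibration in the volume coordinate}\label{S3}

In this section, we compare a closed solution $f$ with an arbitrary set $E$ such
that $|E|=|E_f|=V$ and $P(E)<\infty$.

Let $g_0(r)=Y(f(r))$, extended by zero. We parametrize the profile by
\[
 v=\int_0^r g_0I_1\,dr\in[0,V],
\]
the volume of $E_f$ inside the vertical cylinder of radius $r$. We denote by
$a(v)$, $b(v)$, $X_0(v)$ and $Y_0(v)$ the values of $a$, $b$, $X$ and $Y$ along the
profile. Thus $(X_0)_v=1/Y_0$ and $a_v=a_r/(I_1Y_0)>0$. For $0<v<V$ and $X,Y>0$,
define
\begin{equation}\label{L}
 L(v,X,Y)=a_v(v)\,I_1(X)\,Y+a(v)\,I_1'(X)+b(v)\,\lambda(X)\,\frac{I_2(Y)}{Y}.
\end{equation}

We now attach the corresponding objects to $E$. Let $g(x)=|E_x|$, and let $g^*(X)$,
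$X>0$, be the nonincreasing rearrangement of $g$. Put $v^*(X)=\int_0^Xg^*$. Let
$X_E(v)$, $0<v<V$, be the inverse function of $v^*$, and let $Y_E=g^*(X_E)$. Then
$X_E$ is locally Lipschitz, and $(X_E)_v=1/Y_E$ almost everywhere.

\begin{proposition}\label{lower}
We have $P(E)\geq\int_0^VL(v,X_E,Y_E)\,dv$, with equality for $E=E_f$.
\end{proposition}

\begin{proof}
By \eqref{per}, the pair $(D_x\chi_E,\lambda D_y\chi_E)$ is a vector measure. We
write it as $(\nu_x,\nu_y)\mu$, where $|\nu_x|^2+|\nu_y|^2=1$ and $\mu$ has total
mass $P(E)$. Let $\pi$ be the projection onto $M$, and let $P_M$ and $P_N$ be the
perimeters in the factors. Testing with fields $\varphi(x)\zeta(y)$ and letting
$\zeta\uparrow1$, we see that $g\in BV(M)$ and
\begin{equation}\label{push}
 Dg=\pi_\#D_x\chi_E,\qquad |Dg|\leq\pi_\#|D_x\chi_E| .
\end{equation}
In $\{r>0\}$ the set $E$ has locally finite Riemannian perimeter. There, the
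slicing theorem for sets of finite perimeter gives
\begin{equation}\label{slice}
 |D_y\chi_E|=dx\otimes|D\chi_{E_x}|,
\end{equation}
see \cite{AFP,BCF}.

To the level $Y\geq0$ of $g$ we assign the volume
$\hat v(Y)=\int_{\{g>Y\}}g=v^*(|\{g>Y\}|)$, and we set
\[
 \hat a(Y)=a(\hat v(Y)),\qquad \hat b(Y)=b(\hat v(Y)),\qquad
 \Psi(Y)=\hat b(Y)I_2(Y).
\]
Both $\hat v$ and $b$ are nonincreasing. Hence $\Psi$ is nondecreasing, and
$\Psi(0)=0$.

Let $Z\subset M$ be any negligible Borel set that contains the origin, carries the
singular part of $Dg$, and is such that $g$ is approximately continuous outside
$Z$. The calibration is the unit vector $(\mathbf a,\mathbf b)$ equal to
$(\hat a(g),\hat b(g))$ on $M\setminus Z$ and to $(1,0)$ on $Z$. We claim that
\begin{align}
 P(E)&\geq\int(\mathbf a|\nu_x|+\mathbf b|\nu_y|)\,d\mu\label{c1}\\
 &\geq\int_M\mathbf a\,d|Dg|+\int_M\mathbf b\,\lambda\,P_N(E_x)\,dx\label{c2}\\
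 &\geq\int_0^\infty\hat a(Y)P_M(\{g>Y\})\,dY+\int_M\lambda\,\Psi(g)\,dx\label{c3}\\
 &\geq\int_0^\infty\hat a(Y)I_1(|\{g>Y\}|)\,dY
 +\int_0^\infty\lambda\,\Psi(g^*)\,dX.\label{c4}
\end{align}
Indeed, \eqref{c1} is the Cauchy--Schwarz inequality, and \eqref{c2} follows from
\eqref{push} and \eqref{slice}. For \eqref{c3}, we use the coarea formula for $g$,
the bound $\hat a\leq1$ on $Z$, and the isoperimetric inequality in $N$. For
\eqref{c4}, we use the isoperimetric inequality in $M$ in the first term. In the
second, we apply to the superlevel sets of $\Psi(g)$ the fact that centered balls
minimize $\int\lambda$ among sets of given volume. The monotonicity of $\Psi$
ensures that $\Psi(g^*)$ is the rearrangement of $\Psi(g)$.

Let $F(X)=a(v^*(X))I_1(X)$. This function is continuous and nondecreasing, with
$F(0)=0$, and it is locally Lipschitz where $0<v^*<V$. By Fubini's theorem, the
first term in \eqref{c4} is
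\[
 \int_0^\infty F(|\{g>Y\}|)\,dY=\int_0^\infty F'g^*\,dX
 =\int_0^V\big(a_vI_1(X_E)Y_E+aI_1'(X_E)\big)\,dv .
\]
Since $\hat v(g^*(X))\leq v^*(X)$, the second term is at least
\[
 \int_0^\infty\lambda\,b(v^*)I_2(g^*)\,dX
 =\int_0^Vb\,\lambda(X_E)\frac{I_2(Y_E)}{Y_E}\,dv .
\]
This proves the inequality. For $E=E_f$ we have $(|\nu_x|,|\nu_y|)=(a,b)$, all
sections and level sets are centered balls, and $g_0$ is continuous and strictly
decreasing on $[0,R]$. So every step is an equality.
\end{proof}

The next statement uses convexity in a mass coordinate, in the spirit of
\cite{Mc}. The linearization is not a total derivative. The sign of $G$ bounds it
from below by one.

\begin{proposition}\label{oned}
We have
\[
 \int_0^VL(v,X_E,Y_E)\,dv\geq\int_0^VL(v,X_0,Y_0)\,dv,
\]
and equality implies $X_E=X_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{factor} and the assumption on $\lambda$, each term in \eqref{L} is a
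convex function of $(\log X,\log Y)$. At $(X_0,Y_0)$, the derivatives of $L$ in
these two variables are
\[
 A=\frac{X_0}{I_1}\big[(h-1)(a\ct_1)_r+n_2\kappa\lambda_r\big],\qquad
 B=a_r+\lambda b\Big(I_2'-\frac{I_2}{Y_0}\Big)=\frac{G}{Y_0}>0 .
\]
Let $W=X_0G=BX_0Y_0$. By \eqref{der}, we have $W_v=B-A$. Set
\[
 z=\log\frac{X_E}{X_0},\qquad u=\frac{X_0Y_0}{X_EY_E}.
\]
Then $\log(Y_E/Y_0)=-z-\log u$ and $Wz_v=B(u-1)$. By convexity, for almost every
$v$,
\begin{equation}\label{key}
\begin{split}
 L(v,X_E,Y_E)-L(v,X_0,Y_0)&=Az-B(z+\log u)+\Delta\\
 &=-(Wz)_v+B(u-1-\log u)+\Delta,
\end{split}
\end{equation}
with a remainder $\Delta=\Delta(v)\geq0$.

We estimate the boundary terms, with constants that may depend on $E$ and $f$.
Since $B\leq H$ and $X_0Y_0\leq v$, we have $0<W\leq Hv$. The Sobolev inequality for
$g\in BV(M)$ and H\"older's inequality give $v\leq CX_E^{1/h}$. Hence
$\liminf_{v\to0}Wz\geq0$.

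Near $v=V$, the function $A$ is bounded and $W\to0$, so $W\leq C(V-v)$. By
\eqref{slice} and rearrangement, $\int_0^\infty\lambda I_2(g^*)\,dX\leq P(E)$. Also,
$I_2(Y)\geq cY^{1-1/k}$ for $Y>0$, and $g^*(X)\leq V/X$. Thus, for $X\geq1$,
\[
 V-v^*(X)\leq Cg^*(X)^{1/k}\int_X^\infty\lambda I_2(g^*)\leq CX^{-1/k}.
\]
Hence $z\leq C(1+|\log(V-v)|)$ near $V$, and $\limsup_{v\to V}Wz\leq0$.

Integrating \eqref{key} over compact intervals that exhaust $(0,V)$, we obtain
\[
 \int_0^V\big(L(v,X_E,Y_E)-L(v,X_0,Y_0)\big)\,dv
 \geq\int_0^V\big(B(u-1-\log u)+\Delta\big)\,dv\geq0 .
\]
In case of equality, $u=1$ and $\Delta=0$ almost everywhere. So
$(X_E,Y_E)=(e^zX_0,e^{-z}Y_0)$. By Lemma \ref{factor}, the function
$z\mapsto I_1(e^zX_0)e^{-z}$ is the exponential of a convex function with negative
derivative, and is therefore strictly convex. As $a_v>0$, the identity $\Delta=0$
forces $z=0$.
\end{proof}

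\section{Isoperimetric sets are translations of $E_V$}\label{S4}

We can now solve the isoperimetric problem. By a \emph{translation} we mean a map
$(x,y)\mapsto(\iota_1x,\iota_2y)$, where $\iota_2$ is an isometry of $N$, and
$\iota_1$ is the identity in case (G) and an isometry of $M$ in case (P).
Translations preserve volume and perimeter.

\begin{theorem}\label{main}
Assume {\rm(G)} or {\rm(P)}, and let $V>0$. There is exactly one closed solution $f$
with $|E_f|=V$. Writing $E_V=E_f$, we have
\[
 P(E)\geq P(E_V)
\]
for every measurable set $E\subset M\times N$ with $|E|=V$. Equality holds if and
only if $E$ is a translation of $E_V$, up to a negligible set.
\end{theorem}

\begin{proof}
Take $f$ as in Theorem \ref{exist}. The inequality $P(E)\geq P(E_f)$ follows from
Propositions \ref{lower} and \ref{oned}. Assume that $P(E)=P(E_f)$. Then $X_E=X_0$,
so $g$ and $g_0$ are equimeasurable. Applied to another closed solution of volume
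$V$, this proves the uniqueness of $f$.

Furthermore, \eqref{c1}--\eqref{c4} are equalities for every choice of $Z$. We have
$0<\hat a,\hat b<1$ on $(0,g_0(0))$, and $\Psi$ is strictly increasing on
$[0,g_0(0)]$. Equality in \eqref{c3} shows that almost every section of positive
volume is a ball. Equality in \eqref{c1} gives
\begin{equation}\label{angle}
 \mathbf b\,|D_x\chi_E|=\mathbf a\,\lambda\,|D_y\chi_E|\qquad\text{in }\{r>0\}.
\end{equation}

\emph{Step 1: up to a translation, $g=g_0$ almost everywhere.}
In case (G), centered balls are the only minimizers of $\int\lambda$ at given
volume. So equality in \eqref{c4} yields $\Psi(g)=\Psi(g_0)$, and then $g=g_0$.

In case (P), we argue as in \cite{BZ}. By equality in \eqref{c4}, almost all
superlevel sets of $g$ are balls. By equality in \eqref{c3} and $\hat a<1$, we have
$|Dg|(Z)=0$, so $g\in W^{1,1}(M)$. Let $g_0^{-1}$ be the inverse of $g_0$ on $[0,R]$.
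From \eqref{push}, \eqref{slice} and \eqref{angle} we get
\[
 |\nabla g|\leq\frac{\hat a(g)}{\hat b(g)}I_2(g)=\big|g_0'(g_0^{-1}(g))\big|
 \qquad\text{a.e. in }\{0<g<g_0(0)\}.
\]
For $0<\rho<\rho'<R$, the truncation of $g_0^{-1}(g)$ between $\rho$ and $\rho'$ is
therefore $1$-Lipschitz. For almost all such pairs, $\{g>g_0(\rho)\}$ and
$\{g>g_0(\rho')\}$ are balls of radii $\rho$ and $\rho'$, and the second contains the
$(\rho'-\rho)$-neighborhood of the first. Hence they are concentric. We move their
common center to the origin.

\emph{Step 2: the sections have the same center.}
We add to $Z$ the negligible set where $g\neq g_0$, so that $\mathbf a>0$ everywhere.
Equality in \eqref{c2} then gives $\pi_\#|D_x\chi_E|=|Dg|$. Since
$Dg=-\partial_r|Dg|$, it follows from \eqref{push} that
$D_x\chi_E=-\partial_r|D_x\chi_E|$ in $\{r>0\}$. Together with \eqref{angle} and
\eqref{slice}, this yields
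\begin{equation}\label{radial}
 D_x\chi_E=f_r\,\partial_r\;dx\otimes|D\chi_{E_x}|\qquad\text{in }\{0<r<R\}.
\end{equation}

Let $h\geq2$. By \eqref{radial}, $\chi_E$ does not depend on the angular variables of
$x$ and is nonincreasing in $r$. So the sections are nested balls $B_r$, with
radii $f(r)$ and centers $c(r)$. Nesting implies that
$\operatorname{dist}(c(r),c(r'))\leq|f(r)-f(r')|$, so $c$ is locally Lipschitz on
$(0,R)$. For $\zeta\in C_c^1(N)$ and almost every $r$,
\[
 \frac{d}{dr}\int_{B_r}\zeta
 =\int_{\partial B_r}\zeta\,\big(f_r+\langle c_r,\omega\rangle\big),
\]
where $\omega$ is the unit vector at $c(r)$ pointing to the point of integration.
By \eqref{radial}, the same derivative equals $f_r\int_{\partial B_r}\zeta$. Hence
$c$ is constant.

If $h=1$, this argument gives a center $c_+$ for $x>0$ and a center $c_-$ for $x<0$.
The balls of radius $f(0)$ about $c_+$ and $c_-$ have symmetric difference of
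volume $|D_x\chi_E|(\{0\}\times N)=|Dg|(\{0\})=0$. So $c_+=c_-$.
\end{proof}

In a Grushin space, the dilations $\delta_t(x,y)=(tx,t^{1+\alpha}y)$ multiply volume
by $t^Q$ and perimeter by $t^{Q-1}$, where $Q=h+k(1+\alpha)$.

\begin{theorem}\label{grushin}
Let $h,k\geq1$ and $\alpha>0$. In the Grushin space $\R^h\times\R^k$, the set
$E_1=\{|x|<R,\ |y|<f(|x|)\}$ is bounded and convex, and every measurable set with
$0<|E|<\infty$ satisfies
\[
 P(E)\geq P(E_1)\,|E|^{\frac{Q-1}{Q}} .
\]
Equality holds if and only if $E=\delta_t(E_1)+(0,y_0)$ for some $t>0$ and
$y_0\in\R^k$, up to a negligible set. For $k=1$, the inequality is \eqref{sharp}.
\end{theorem}

\begin{proof}
We dilate $E$ to unit volume and apply Theorem \ref{main}. The set $E_1$ is convex
because $f$ is concave and decreasing. For $k=1$, the profile in Remark
\ref{explicit} with $R=1$ gives
\[
 |E_f|=2\omega_h\int_0^{\pi/2}\sin^Q\theta\,d\theta,\qquad
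 P(E_f)=2h\omega_h\int_0^{\pi/2}\sin^{Q-2}\theta\,d\theta=\frac{hQ}{Q-1}|E_f| .
\]
This is the constant in \eqref{sharp}.
\end{proof}

\begin{remark}
In a Grushin space, the spheres $\partial E_V$ are the dilations of $\partial E_1$,
so they foliate the complement of the origin.
\end{remark}

\begin{remark}
In an $H$-type group, the horizontal perimeter of a set that is spherically
symmetric in the first layer is a Grushin perimeter with $\alpha=1$, see \cite{FM}.
So Theorem \ref{grushin} gives the uniqueness of the minimizer in that class. It
does not decide the problem without symmetry in those groups.
\end{remark}

\section{Embedded CMC hypersurfaces in products of hyperbolic spaces}\label{S5}

In this last section, we show that in case (P) the condition $G>0$ holds on every
embedded CMC sphere.

\begin{theorem}\label{alex}
Let $M$ be a hyperbolic space and $N$ a hyperbolic or Euclidean space. Every
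compact connected embedded CMC hypersurface $\Sigma\subset M\times N$ is congruent
to $\partial E_V$ for some $V>0$. Two such hypersurfaces with the same mean
curvature are congruent.
\end{theorem}

\begin{proof}
Place the center of mass of $\Sigma$ at the origin. As in \cite{HH}, we apply
Alexandrov's reflection method along each geodesic through the origin of either
factor. It shows that $\Sigma$ is $O(h)\times O(k)$-invariant, and that its outer
normal has positive components along $\partial_r$ and $\partial_s$ where $r,s>0$. So
the profile of $\Sigma$ solves \eqref{ode} for $0<t<T$, with $0<\theta<\pi/2$. It
starts orthogonally from the axis $r=0$ and ends orthogonally on the axis $s=0$.

We claim that $q\geq0$. Let $\kappa_1=a\ct_1$ and $c_i=\cn_i^{-2}$, so that
$\dot c_1\leq0\leq\dot c_2$. Define
\[
 p=\dot\theta-c_1\kappa_1,\qquad D=p-q=c_2\kappa-c_1\kappa_1 .
\]
Since $\Sigma$ is real-analytic, $p$ and $q$ are analytic on $[0,T]$, and
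$p(0)=q(T)=0$. From $\dot\kappa_1=bp\ct_1$, $\dot\kappa=-aq\ct_2$ and \eqref{ode}, we
compute
\begin{align}
 \dot q&=-(h-1)bp\ct_1+(k-1+c_2)aq\ct_2-\dot c_2\kappa,\label{dq}\\
 \dot D+c_1bD\ct_1&=\dot c_2\kappa-\dot c_1\kappa_1
 -(c_2a\ct_2+c_1b\ct_1)q.\label{dD}
\end{align}

Suppose that $q$ takes negative values. Let $(t_0,t_1)$ be the first maximal open
subinterval of $(0,T)$ on which $q<0$, so that $q(t_1)=0$. If $t_0>0$, then Lemma
\ref{sign} and \eqref{der} give $p(t_0)>0$. If $t_0=0$, then $p(t_0)=0$. In both
cases $D(t_0)\geq0$. The right-hand side of \eqref{dD} is positive on $(t_0,t_1)$,
so $D>0$ on $(t_0,t_1]$. In particular, $p(t_1)>0$. By \eqref{dq}, the negative
function $q$ is then decreasing just before $t_1$. This contradicts $q(t_1)=0$, and
the claim follows.

By Lemma \ref{sign}, $G$ is strictly decreasing. Since $G(T)=0$, the profile is a
closed solution. Hence $\Sigma=\partial E_V$ for some $V$.

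It remains to show that the mean curvature $H(V)$ of $\partial E_V$ is strictly
decreasing. We use a standard concavity argument for $\mathcal I(V)=P(E_V)$. By
Steps 2--4 in the proof of Theorem \ref{exist}, the sets $E_V$ with $V$ in a compact
interval form a compact family in $L^1$. Hence $\mathcal I$ is lower
semicontinuous.

The sphere $\partial E_V$ is smooth, being an isoperimetric boundary of class $C^1$.
The normal component of a Killing field that is not everywhere tangent to it is a
Jacobi field that changes sign. So the second variation of $P-H(V)|\cdot|$ has a
negative first eigenvalue, with a positive eigenfunction. We deform
$\partial E_V$ with this normal speed and express area as a function of volume.
This gives a smooth function $J\geq\mathcal I$ near $V$ such that
\[
 J(V)=\mathcal I(V),\qquad J'(V)=H(V),\qquad J''(V)<0 .
\]
Thus the difference between $\mathcal I$ and an affine function has no local
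minimum. It follows that $\mathcal I$ is strictly concave and that $H(V)$ is a
supergradient of $\mathcal I$ at $V$. Therefore $H(V)$ is strictly decreasing.
\end{proof}

\end{document}
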